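\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks

\begin{document}
\title{Extremals of the Functional Determinant on the Eight-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We prove that, among the conformal metrics of a given volume on $S^8$, the determinant of the conformal Laplacian is minimized exactly by the round ones. This settles Branson's conjecture for this operator in dimension eight, the first case beyond the known dimensions two, four and six. The proof rests on an explicit Polyakov formula for locally conformally flat eight-manifolds and on a pointwise lower bound for a potential of the volume measure.

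\section{Introduction and statement of the results}

The determinant of a conformally covariant operator is a non-local spectral invariant whose conformal variation is local. Let $(M^n,g)$ be a closed Riemannian manifold, $A$ its Schouten tensor and $J=\mathrm{Scal}/(2n-2)$. Write $\Delta=\dv\nabla$. If the conformal Laplacian $Y_g=-\Delta+\frac{n-2}{2}J$ is positive, one sets
$$\zeta_g(s)=\mathrm{Tr}\,Y_g^{-s},\qquad \det Y_g=e^{-\zeta_g'(0)}.$$
On surfaces the zero eigenvalue is omitted. Polyakov's formula \cite{Pol} and Onofri's inequality \cite{On} then show that the round metric maximizes the determinant on $S^2$ at fixed area; see also \cite{OPS}. In dimension four the variation was integrated by Branson and \O rsted \cite{BO3}, and Branson, Chang and Yang \cite{BCY} proved that the round metric is the minimizer in its conformal class. Branson \cite{Br} proved that on $S^6$ it is the maximizer. He conjectured that the pattern continues: for every even $n$, the round metrics minimize $(-1)^{n/2}\det Y_g$ among conformal metrics of fixed volume on $S^n$ (see \cite{Br0,Br}). Later accounts of the formulas up to dimension six are given in \cite{Br2,Ju}, and local results transverse to the conformal class are proved in \cite{Ok,MO}. To our knowledge, no case $n\ge8$ of the conjecture has been proved.

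We treat $n=8$ by the scheme that Maalaoui \cite{Ma}, following \cite{BO3,CY}, applies to the $P'$-operator of a CR three-manifold. One identifies the variation of $\zeta'(0)$ with a heat coefficient, reduces this coefficient by invariant theory, fixes constants on a model space and integrates. An inequality of Beckner--Onofri type then controls the volume term, and the mixed terms are absorbed into squares.

Let $P$ and $Q$ be the GJMS operator and the $Q$-curvature of order eight. On the unit sphere $S^8$ one has $Q=7!$ and $P=\lambda(\lambda+6)(\lambda+10)(\lambda+12)$, where $\lambda=-\Delta$. Put
\begin{gather*}
T_0=(\Delta J)^2,\qquad T_1=J|\nabla J|^2,\qquad T_2=A(\nabla J,\nabla J),\qquad T_3=|A|^2\Delta J,\\
T_4=848J^4-2368J^2|A|^2+1152J\tr A^3+396|A|^4,\\
L=67T_0+712T_1-496T_2+372T_3+T_4,\qquad \kappa=680400\,(4\pi)^4 .
\end{gather*}

\begin{theorem}[Polyakov formula]\label{t1}
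Let $(M^8,g_0)$ be closed and locally conformally flat, with $Y_{g_0}>0$. For $g=e^{2w}g_0$,
$$\kappa\ln\frac{\det Y_g}{\det Y_{g_0}}=23\int_M(wP_{g_0}w+2Q_{g_0}w)\,dv_{g_0}+\int_ML_g\,dv_g-\int_ML_{g_0}\,dv_{g_0}.$$
\end{theorem}

A closely related flat-space expression, the dilaton effective action of a free scalar field in dimension eight, was studied by Elvang and Olson \cite{EO}. Our main result is the following.

\begin{theorem}\label{t2}
Let $g_0$ be the round metric of $S^8$, and let $g$ be a smooth conformal metric with the same volume. Then
$$\det Y_g\ge\det Y_{g_0}.$$
Equality holds if and only if $g$ is the pull-back of $g_0$ by a conformal diffeomorphism.
\end{theorem}

In dimensions four and six, the $Q$-curvature part of the formula is handled by Beckner's inequality \cite{Be}, and the local part is handled separately. Here we estimate the two parts together. We linearize the volume term by duality. The dual variable is a potential of the volume measure, so it is bounded below pointwise by an absolute constant. This one-sided bound allows us to complete the squares. We make no claim about $n\ge10$, or about Branson's companion conjecture for the Dirac operator.

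\section{Heat coefficients and conformal variation}

We write $\doteq$ for equality modulo divergences. Let $g_0$ be the unit round metric of $S^8$ and $g=e^{2w}g_0$. With derivatives taken with respect to $g_0$, set
\begin{gather*}
\xi=\nabla w,\quad W=\nabla^2w,\quad a=\Delta w,\quad b=\nabla a,\quad h=\Delta a,\quad p=|\xi|^2,\quad q=|W|^2,\quad q_3=\tr W^3,\\
r_k=\langle W^k\xi,\xi\rangle,\quad r=r_1,\qquad s_k=\langle W^k\xi,b\rangle,\quad s=s_0 .
\end{gather*}
If $j=a+3p-4$ and $X=dj-2j\,dw$, then
\begin{equation}\label{change}
A_g=\tfrac{1-p}{2}g_0-W+\xi\otimes\xi,\quad e^{2w}J_g=-j,\quad e^{2w}dJ_g=-X,\quad e^{4w}\Delta_gJ_g=-\dv X-4X(\xi).
\end{equation}
The Ricci identity $\nabla_iW_{jk}-\nabla_jW_{ik}=\delta_{ik}\xi_j-\delta_{jk}\xi_i$ gives
$$\theta:=\dv(W\xi)=q+s+7p,\qquad \dv(W^2\xi)=s_1+\tfrac12\langle\xi,\nabla q\rangle+q_3+ap+6r .$$
Taking divergences of monomial multiples of $\xi$, $b$, $W\xi$ and $W^2\xi$, we obtain
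\begin{equation}\label{id0}
a^{i+1}p^k+i\,a^{i-1}p^ks+2k\,a^ip^{k-1}r\doteq0\qquad(i,k\ge0)
\end{equation}
and
\begin{equation}\label{id}
\begin{gathered}
ha\doteq-|b|^2,\qquad ha^2\doteq-2a|b|^2,\qquad W(b,b)\doteq-hs-\tfrac14ha^2,\\
hp\doteq-2s_1,\qquad hap\doteq-p|b|^2-2as_1,\qquad hp^2\doteq-4ps_1,\\
\theta\doteq0,\qquad 2r_2\doteq-p\theta,\qquad 4pr_2\doteq-p^2\theta,\\
s_1\doteq-a\theta,\qquad 2as_1\doteq-a^2\theta,\qquad ps_1\doteq-2ar_2-ap\theta,\\
q_3\doteq\tfrac12aq-s_1-ap-6r,\qquad aq_3\doteq\tfrac12(a^2q+qs)-s_2-as_1-a^2p-6ar,\\
pq_3\doteq\tfrac12apq+qr-2r_3-ps_1-ap^2-6pr,\\
2r_3\doteq ar_2-2r\theta,\qquad hr\doteq as_1-2s_2-s\theta .
\end{gathered}
\end{equation}
The last line comes from the fields $2rW\xi-r_2\xi$ and $rb-s_1\xi+sW\xi$.

We expand $e^{8w}T_i(g)-T_i(g_0)$ by \eqref{change}, and use \eqref{id0} and \eqref{id} to remove the monomials that do not appear in Table~1. The identities for $r_2$, $pr_2$ and $pq_3$ are not used yet. The table lists the resulting coefficients. For a flat background the computation is the same, and only the monomials with eight derivatives remain.

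\begin{table}[ht]\centering\footnotesize
$\begin{array}{c|rrrrr||c|rrrrr}
&T_0&T_1&T_2&T_3&T_4&&T_0&T_1&T_2&T_3&T_4\\\hline
h^2&1&0&0&0&0&pr_2&0&-108&54&0&-10368\\
hs&16&0&1&0&0&p^2q&-288&0&0&12&-14544\\
hq&12&0&0&-1&0&apr&1200&0&-12&24&26832\\
ha^2&-4&1/2&1/4&0&0&a^2p^2&676&-72&8&34&28108\\
p|b|^2&28&-3&-1/2&1&0&ap^3&768&-144&24&64&40320\\
s^2&40&0&1&-2&0&p^4&576&-108&18&48&30240\\
qs&48&0&-6&-12&0&|b|^2&-16&4&1/2&-1&0\\
q^2&36&0&0&-6&396&a^3&-244&40&-4&-9&-8896\\
aq_3&48&0&12&4&1152&aq&392&-48&10&4&9512\\
a^2q&-112&6&-14&-4&-2368&r_2&0&144&-78&0&13824\\
a^4&36&-10/3&8/3&4/3&848&pq&888&0&0&-56&42360\\
qr&-48&0&-12&-16&-1584&ar&-1552&0&88&32&-32848\\
r_3&-192&0&-48&-16&0&a^2p&-1936&186&-44&-62&-84376\\
pq_3&0&0&0&0&3456&ap^2&-3908&684&-52&-230&-199100\\
apq&-360&36&-6&0&-11688&p^3&-3552&432&-30&-220&-207312\\
ar_2&-288&36&18&-8&-3456&a^2&64&-64&-8&16&29596\\
a^2r&368&-36&4&12&4736&ap&3256&-720&62&180&253672\\
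a^3p&264&-34&4&10&7808&p^2&5476&-576&-16&270&472108\\
r^2&144&0&36&24&1584&p&0&256&32&-64&-236768
\end{array}$
\caption{The densities $e^{8w}T_i(g)-T_i(g_0)$ on $S^8$, modulo divergences.}
\end{table}

Consider a density on the flat torus $\mathbb T^8$ that is homogeneous of degree $N\le4$ in $w$. Its \emph{symbol} is the coefficient of $\varepsilon_1\cdots\varepsilon_N$ in its mean value at $w=\sum\varepsilon_je^{ik_j\cdot x}$, where $\sum k_j=0$. For our densities this is a polynomial in the products $k_i\cdot k_j$, so it can be evaluated on any symmetric matrix with zero row sums.

For $N=3$ put $x_i=|k_i|^2$. The symbols of $hs$, $hq$ and $ha^2$ are the cyclic sums of
\begin{equation}\label{sym3}
\tfrac12x_1^2(x_2+x_3)(x_1-x_2-x_3),\qquad \tfrac12x_1^2(x_1-x_2-x_3)^2,\qquad 2x_1^2x_2x_3 ,
\end{equation}
and they are linearly independent. For $N=4$ we take
$$k_1\cdot k_2=k_3\cdot k_4=\alpha_1,\quad k_1\cdot k_3=k_2\cdot k_4=\alpha_2,\quad k_1\cdot k_4=k_2\cdot k_3=\alpha_3,\quad |k_i|^2=x=-\textstyle\sum\alpha_i .$$
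The symbols are then
\begin{equation}\label{sym4}
\begin{gathered}
p|b|^2,\ s^2,\ a^2q\mapsto8x^2\textstyle\sum\alpha_i^2,\qquad qs\mapsto8x\sum\alpha_i^3,\qquad q^2\mapsto8\sum\alpha_i^4,\\
a^4\mapsto24x^4,\qquad aq_3\mapsto24x\alpha_1\alpha_2\alpha_3 .
\end{gathered}
\end{equation}
Those of $a^4$, $a^2q$, $aq_3$ and $q^2$ are linearly independent. Let $\mathcal V$ be the space of formal linear combinations
\begin{equation}\label{V}
c_0T_0+c_1T_1+c_2T_2+c_3T_3+c_4J^4+c_5J^2|A|^2+c_6J\tr A^3+c_7|A|^4 .
\end{equation}
Looking successively at degrees two, three and four, we see that \emph{an element of $\mathcal V$ whose integral vanishes for all conformal metrics on $\mathbb T^8$ is zero.}

In dimension $n$, let $U_g$ be the coefficient of $t^{(8-n)/2}$ in the expansion of $e^{-tY_g}(x,x)$. Let $\delta$ denote the variation of $e^{2w}g$ in the direction $\delta w$. We use the following known facts.
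\begin{itemize}
\item $\delta\int U\,dv=(n-8)\int\delta w\,U\,dv$. If $n=8$ and $Y>0$, then $\zeta(0)=\int U\,dv$ and $\delta\ln\det Y=-2\int\delta w\,U\,dv$ \cite{BO1,BO2}.
\item $\delta\int Q\,dv=(n-8)\int\delta w\,Q\,dv$ for $n\ge8$, and $e^{8w}Q_{e^{2w}g}=Q_g+P_gw$ for $n=8$ \cite{Br}.
\item For $n\ge 8$, both $(4\pi)^{n/2}U$ and $Q$ are universal linear combinations of complete contractions of the curvature and its derivatives. The coefficients are rational in $n$ and regular at $n=8$ \cite{Gi,Br,GP}.
\item On $S^8$ one has $\zeta(0)=-23/113400$ \cite{CD}.
\end{itemize}

\begin{proposition}\label{struct}
There is $L'\in\mathcal V$ such that, on every closed locally conformally flat eight-manifold,
$$-2\kappa\int\delta w\,U\,dv=46\int\delta w\,Q\,dv+\delta\int L'\,dv .$$
\end{proposition}

\noindent{\it Proof:} We use Branson's continuation in the dimension \cite{Br}. On a locally conformally flat $n$-manifold the curvature is determined by $A$, the tensor $\nabla A$ is totally symmetric, and
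\begin{equation}\label{sim}
\Delta A=\nabla^2J+nA^2-|A|^2g .
\end{equation}
Consider the complete contractions of weight eight, modulo divergences. The linear ones vanish. The quadratic ones reduce to $T_0$, up to terms of higher degree in $A$. The cubic ones reduce to $T_1,T_2,T_3$, $J|\nabla A|^2$ and $A^{ij}\langle\nabla_iA,\nabla_jA\rangle$. The last two are removed by pairing \eqref{sim} with $JA$ and with $A^2$. Among the five quartic contractions we replace $\tr A^4$ by the elementary symmetric function $\sigma_4(A)$. These reductions are polynomial in $n$. Therefore
$$Z_n:=-1360800\,(4\pi)^{n/2}U-46Q\doteq E_n,$$
where $E_n\in\mathcal V\oplus\mathbb R\sigma_4$ is rational in $n$ and regular at $n=8$.

For $n=8$ the integrals of $Z_8$ and $\sigma_4$ are conformally invariant, the latter by the Chern--Gauss--Bonnet formula. Both vanish on $\mathbb T^8$, so $E_8$ is a multiple of $\sigma_4$. Since $7!\Vol(S^8)=6(4\pi)^4$, the value of $\zeta(0)$ gives $\int_{S^8}Z_8\,dv=0$. Hence $E_8=0$, and $E_n=(n-8)E_n'$ with $E'_n$ regular at $n=8$.

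For $n>8$ it follows that $Z_n$ is the conformal gradient of $\int E_n'\,dv$. Evaluate this local identity on $e^{2w}|dx|^2$, with $w$ depending on eight coordinates only. Both sides are rational in $n$, so the identity also holds for $n=8$. We take for $L'$ the component of $E_8'$ in $\mathcal V$. \hfill$\Box$

\section{The expression for the determinant in dimension eight}

We find the coefficients of $L'$ on the torus. By Proposition \ref{struct}, the functional
$$\mathcal A(w)=\int_{\mathbb T^8}\big(23h^2+e^{8w}L'_g\big)\,dx$$
satisfies $\delta\mathcal A=-2\kappa\int\delta w\,U_g\,dv_g$. For vectors $l_1,\dots,l_m$ with sum zero, put $z_i=l_1+\dots+l_i$ and
$$v=\sum_{i<j}u_iu_j|z_i-z_j|^2,\qquad E(l_1,\dots,l_m)=\mathbb E[v^4],$$
where $u$ is uniformly distributed on the simplex $\{u_i\ge0,\ \sum u_i=1\}$. These numbers are computed from
\begin{equation}\label{dir}
\mathbb E\Big[\prod u_i^{n_i}\Big]=\frac{(m-1)!\prod n_i!}{(m+7)!}\qquad\Big(\sum n_i=8\Big).
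\end{equation}

\begin{proposition}
The part of $\mathcal A$ of degree $N$ has the symbol
$$\mu_N=28350\cdot2^N\sum(-1)^mE(k_{B_1},\dots,k_{B_m}),\qquad k_B=\sum_{i\in B}k_i .$$
The sum runs over the cyclically ordered partitions of $\{1,\dots,N\}$ into $m\ge2$ blocks.
\end{proposition}

\noindent{\it Proof:} Write $e^{2w}=1+f$. The operator $Y_g$ is conjugate to $-e^{-2w}\Delta$ by a multiplication operator. Thus $2\int\delta w\,U_g\,dv_g$ is the coefficient of $\tau^{-1}$ in the expansion of $\mathrm{Tr}[\delta f\,(-\Delta+\tau+\tau f)^{-1}]$ as $\tau\to\infty$. The expansion is taken in the symbolic calculus with parameter, and this coefficient collects the terms with eight derivatives.

Expand in powers of $f$. The term with $m$ Fourier modes $l_1,\dots,l_m$, one of which belongs to $\delta f$, carries the factor
$$(-\tau)^{m-1}\int_{\mathbb R^8}\prod_{i=1}^m\big(|\eta+z_i|^2+\tau\big)^{-1}\frac{d\eta}{(2\pi)^8}.$$
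By Feynman's formula and a translation of $\eta$, we may replace the product by $\mathbb E(|\eta|^2+\tau+v)^{-m}$. The part of degree eight in the $l_i$ is the convergent integral
$$(-\tau)^{m-1}\binom{m+3}{4}\mathbb E[v^4]\int_{\mathbb R^8}\frac{(2\pi)^{-8}\,d\eta}{(|\eta|^2+\tau)^{m+4}}=\frac{(-1)^{m-1}\,\mathbb E[v^4]}{24(4\pi)^4\,\tau}.$$
Since $E$ is cyclically invariant, the Taylor series of $\mathcal A/\Vol(\mathbb T^8)$ in $f$ is
$$28350\sum_{m\ge2}\frac{(-1)^m}{m}\sum_{l_1+\dots+l_m=0}E(l_1,\dots,l_m)\prod\hat f(l_i).$$
Substituting $f=e^{2w}-1$ gives the statement. \hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{t1}:} Write $L'$ as in \eqref{V}. We have $E(k,-k)=|k|^8/630$, so $\mu_2=180|k|^8$. This gives $23+c_0=90$, that is $c_0=67$. Next, \eqref{dir} gives
$$\mu_3=72\Big(3\sum x_i^4-2\sum_{i\ne j}x_i^3x_j-2\sum_{i<j}x_i^2x_j^2-3x_1x_2x_3\sum x_i\Big).$$
By \eqref{sym3} this is the symbol of $576hs+432hq-36ha^2$. Table~1 then yields $c_1=712$, $c_2=-496$ and $c_3=372$. The quartic part of $\mathcal A$ is therefore the integral of
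$$360p|b|^2+1440s^2+1728qs+d_4a^4+d_5a^2q+d_6aq_3+d_7q^2,$$
where $(d_4,d_5,d_6,d_7)=(c_4-788,\ c_5+2224,\ c_6-1248,\ c_7+180)$. On the other hand, with $y_i=2x+2\alpha_i$,
\begin{align*}
\frac{\mu_4}{453600}={}&\frac{4x^4+\sum y_i^4}{630}-4\sum_i\mathbb E\big(xu_1(u_2+u_3)+y_iu_2u_3\big)^4\\
&+2\sum_{i<j}\mathbb E\big(x(u_1+u_3)(u_2+u_4)+y_iu_1u_3+y_ju_2u_4\big)^4 .
\end{align*}
We evaluate these three terms by \eqref{dir} at four points, and compare with \eqref{sym4}:
$$\begin{array}{c|l|l}
\alpha&\mu_4&\text{equation}\\\hline
(1,-1,0)&23040-18432+4608&d_7=576\\
(0,0,-1)&25920-73152+52704&3d_4+d_5+d_7=612\\
(1,-1,-1)&187200-273600+125280&d_4+d_5+d_6+d_7=396\\
(-1,-1,-1)&786240-3609792+3194208&81d_4+9d_5-3d_6+d_7=4428
\end{array}$$
The solution is $(60,-144,-96,576)$, which means that $L'=L$. The theorem follows by integrating Proposition \ref{struct} along $e^{2\varepsilon w}g_0$, $0\le\varepsilon\le1$. \hfill$\Box$

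\section{An entropy inequality for balanced measures}

From now on $\sigma$ is the uniform probability measure on $S^8\subset\mathbb R^9$, and $(f_1,f_2)=\int f_1f_2\,d\sigma$. For a probability density $\nu$ we write $d\nu=\nu\,d\sigma$ and $\Ent\nu=\int\ln\nu\,d\nu$. We call $\nu$ \emph{balanced} if $\int x\,d\nu=0$. The operator $P^{-1}$ is taken to be zero on constants.

Put $z=1-x\cdot y$. Away from the diagonal,
$$\Delta z^{-k}=2k(k-3)z^{-k-1}+k(7-k)z^{-k},\qquad \Delta\ln z=6z^{-1}-7 .$$
The means of $z^{-1},z^{-2},z^{-3}$ are thus $\frac76,\frac74,\frac{35}8$, and $\frac2{105}z^{-3}$ is the kernel of $(\lambda+12)^{-1}$. It follows that
\begin{equation}\label{ker}
\frac{19320}{(\lambda+6)(\lambda+10)}\ \text{ has kernel }\ 92z^{-2}+138z^{-1},\qquad 7!\,P^{-1}\ \text{ has kernel }\ -\ln z+\text{const}.
\end{equation}

The next inequality doubles, for balanced densities, the constant in the logarithmic Hardy--Littlewood--Sobolev inequality \cite{Be,CL}. It is a dual form of the inequality known as the Chang--Yang conjecture, proved on $S^2$ in \cite{GM}. The strategy below combines an integral identity with rigidity of stable critical points. We recall it from recent work of Gui, Li, Wei and Ye on that conjecture in higher dimensions, and claim no novelty for it. We give a complete proof of the form we need.

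\begin{proposition}\label{ent}
Every smooth balanced density on $S^8$ satisfies $\Ent\nu\ge8!\,(\nu,P^{-1}\nu)$.
\end{proposition}

\noindent{\it Proof:} Fix $1<\gamma<2$ and let $K=8!\gamma P^{-1}$. Its kernel is $-16\gamma\ln|x-y|+\text{const}$, and it acts by $\gamma$ on linear functions. It suffices to show that $I(\nu)=\Ent\nu-\frac12(\nu,K\nu)$ is minimized by $\nu=1$ among balanced densities of finite entropy.

\emph{Existence.} Let $0<\beta<8$, $0<\epsilon<1$ and $m_\epsilon=\sup_x\int_{|x-y|<\epsilon}d\nu(y)$. Young's inequality $uv\le u\ln_+u+e^v$, for $u\ge0$, gives
\begin{equation}\label{near}
\beta\iint_{|x-y|<\epsilon}\ln\frac1{|x-y|}\,d\nu\,d\nu\le m_\epsilon(\Ent\nu+1)+C_\beta\,\epsilon^{8-\beta}.
\end{equation}
Balancing implies $m_\epsilon\le(2-\epsilon^2/2)^{-1}$. For $\beta$ near $8$ and $\epsilon$ small we get $I\ge c\Ent\nu-C$ with $c>0$. A minimizing sequence therefore has bounded entropy. It has a weak limit in $L^1$ along a subsequence, and $m_\epsilon\to0$ uniformly on it as $\epsilon\to0$. By \eqref{near} the quadratic term converges, so the limit $\nu$ is a minimizer.

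The function $K\nu$ is bounded, again by Young's inequality. Since $K\ge0$, the density $\nu$ also minimizes the strictly convex functional $\nu'\mapsto\Ent\nu'-(\nu',K\nu)$ among balanced densities. Hence $\ln\nu=K\nu+l\cdot x+\text{const}$, where $l\in\mathbb R^9$ minimizes $\int e^{K\nu+l\cdot x}d\sigma$. By elliptic regularity, $\nu$ is smooth and positive.

\emph{Two identities.} For a tangent vector field $X$, the equation $\int\dv(\nu X)\,d\sigma=0$ reads
\begin{equation}\label{poh}
\int(\dv X+l\cdot X)\,d\nu=8\gamma\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,d\nu\,d\nu .
\end{equation}
For $X=\nabla(l\cdot x)$ the integrand on the right is $-\frac12l\cdot(x+y)$. Balancing then gives $\int|X|^2d\nu=0$, so $l=0$.

Choose coordinates in which the matrix $\int x_ix_j\,d\nu$ is diagonal, with largest entry $m=\int x_1^2\,d\nu\in[\frac19,1)$. For $X=\frac12\nabla x_1^2$, identity \eqref{poh} becomes
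$$9m-1=8\gamma(m-\Omega),\qquad \Omega=\iint\frac{(x_1-y_1)^2}{|x-y|^2}\,d\nu\,d\nu .$$
The double integrals of $(x_1-y_1)^2$ and of $(x_1-y_1)^2|x-y|^2$ are $2m$ and $4m(1+m)$. So $\Omega\ge m/(1+m)$ by the Cauchy--Schwarz inequality. This gives $(9m-1)(1+m)<16m^2$, and hence $m<\frac17$.

\emph{Stability.} Let $D(\eta,\eta')=\int\eta\eta'\,d\nu-(\nu\eta,K(\nu\eta'))$. By minimality, $D(\eta,\eta)\ge0$ for every smooth $\eta$ that is orthogonal in $L^2(\nu)$ to $1,x_1,\dots,x_9$. Define $\chi$ by $\nu\chi=\dv(\nu\nabla x_1)$. Integration by parts, with the formula for the integrand of \eqref{poh} used above, gives
$$\int\chi\,d\nu=0,\qquad \int\chi x_j\,d\nu=-(1-m)\delta_{1j},\qquad K(\nu\chi)=\chi-8(\gamma-1)x_1 .$$
Thus $\eta=\chi+cx_1$ is admissible for $c=(1-m)/m$. The linear part of $\nu x_1$ is $9mx_1$, so $D(x_1,x_1)\le m-9\gamma m^2$, with equality only if $\nu x_1=9mx_1$. Consequently
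$$0\le D(\eta,\eta)=8(\gamma-1)cm+c^2D(x_1,x_1)\le c\,(1-9m)(1-\gamma m)\le0 .$$
Equality holds throughout, and so $\nu=1$. \hfill$\Box$

\section{The scaling invariant functional}

For $g=e^{2w}g_0$ on $S^8$, set
$$F(w)=\ln\frac{\det Y_g}{\det Y_{g_0}}+\frac{\zeta(0)}4\ln\int e^{8w}d\sigma .$$
This quantity is unchanged by scaling $g$ and by pulling it back by a conformal diffeomorphism. By Hersch's lemma \cite{He}, such a pull-back can be chosen to put the center of mass of the volume at the origin. We may therefore assume that $\nu=e^{8w}$ is a balanced probability density. With $\kappa'=5\kappa/(2\Vol(S^8))$, we shall prove that
\begin{equation}\label{goal}
\kappa'F(w)\ge484\int|\nabla w|^2d\sigma .
\end{equation}

We first put Theorem \ref{t1} in a convenient form. Combine the columns of Table~1 as in $L$, add $23wPw\doteq23(h^2+28|b|^2+252a^2+720p)$, and multiply by $\frac52$. Remove $pq_3$, $pr_2$ and $r_2$ by \eqref{id}. Then use the identities for $hap$, $hr$ and $hp^2$ to bring in the terms $-390hap-120hr-450hp^2$; this cancels $aq_3$. Finally remove $r_3$, and trade $ar_2$ for $ps_1$. The result is
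\begin{equation}\label{FG}
\kappa'F(w)=\int G\,d\sigma+579600\int w\,d\sigma,
\end{equation}
where $R_1=48s+36q-3a^2-13ap-4r-15p^2$ and
\begin{align*}
G={}&225h^2+30hR_1+510p|b+2W\xi|^2+3480s^2+4080qs+4800rs\\
&+1440q^2-270a^2q+80a^4+1440qr-1200apq+3120a^2r+1320a^3p\\
&+5760r^2-2040pr_2+20160apr+5760a^2p^2-2160p^2q+2880ap^3+2160p^4\\
&+4500|b|^2+4680a^3-4680aq-10890a^2p+8760pq-30720ar-960ap^2-12720p^3\\
&+10080a^2-11520ap-13440p^2-194040p .
\end{align*}
Let $t=q-a^2/8$ be the squared norm of the trace-free Hessian of $w$.

\begin{proposition}\label{dual}
If $e^{8w}$ is a balanced probability density, there is a smooth function $\varphi\ge-92$ such that
$$579600\int w\,d\sigma\ge\int\big(7\varphi^2-30\varphi(h-6a)-31200\,t\big)\,d\sigma .$$
\end{proposition}

\noindent{\it Proof:} Let $\nu=e^{8w}$, $B=(\lambda+6)(\lambda+10)$ and $\varphi=19320B^{-1}(\nu-1)$. Balancing gives $\int z\,d\nu(y)=1$ for every $x$. By \eqref{ker} and Jensen's inequality,
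$$\varphi(x)=\int(92z^{-2}+138z^{-1})\,d\nu(y)-322\ge-92 .$$
We have $\int w\,d\sigma=\frac18\Ent\nu-(w,\nu-1)$. Proposition \ref{ent} therefore gives
$$579600\int w\,d\sigma\ge\tfrac{180}{23}(\varphi,B^2P^{-1}\varphi)-30(Bw,\varphi).$$
Now $Bw=h-6a+10(\lambda+6)w$ and $\int t\,d\sigma=\frac78(w,\lambda(\lambda-8)w)$. The function $\varphi$ has no spherical harmonics of degree $0$ or $1$. So it suffices to check that, for each eigenvalue $\lambda\ge18$, the quadratic form
$$27300\lambda(\lambda-8)\,u^2-300(\lambda+6)\,uv+\frac{19\lambda^2+948\lambda+10800}{23\lambda(\lambda+12)}\,v^2$$
is nonnegative. This follows from $23\cdot150^2<19\cdot27300$ and
$$(\lambda-8)(19\lambda^2+948\lambda+10800)-19(\lambda+6)^2(\lambda+12)=340\lambda^2-204\lambda-94608>0 .$$
\hfill$\Box$

We also need an elementary inequality.

\begin{lemma}\label{poly}
Let
$$\Psi_4=23a^4+70a^3p-11a^2p^2-22ap^3+333p^4,\qquad \Psi_3=-226a^3-1980a^2p-1164ap^2+5195p^3 .$$
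Then $\Psi_4+\Psi_3+3600(a+p)^2\ge0$ for all $a\in\mathbb R$ and $p\ge0$.
\end{lemma}

\noindent{\it Proof:} If $\Psi_4\ge H^2$, then $\Psi_4+3600(a+p)^2\ge120(a+p)H$. For $a\ge0$ take $H=4a^2+9ap-2p^2$. Then
\begin{align*}
\Psi_4-H^2&=6(a^2-6p^2)^2+(a^2-ap-6p^2)^2+p^2(7a^2+2ap+77p^2),\\
\Psi_3+120(a+p)H&=254(a+2p)(a-2p)^2+p(88a^2+692ap+2923p^2).
\end{align*}
For $a\le0$ take $H=5p^2-2a^2$. Then
\begin{align*}
\Psi_4-H^2&=16(a^2+2ap-2p^2)^2+3(a^2+ap-3p^2)^2+p^2(24a^2+124ap+217p^2),\\
\Psi_3+120(a+p)H&=-466a(a+3p)^2+p(576a^2+3630ap+5795p^2).
\end{align*}
The quadratic form at the end of each of these four lines is positive definite. \hfill$\Box$

\begin{proposition}\label{sos}
For all smooth functions $w$ and $\varphi\ge-92$ on $S^8$,
$$\int\big(G+7\varphi^2-30\varphi(h-6a)-31200\,t\big)\,d\sigma\ge484\int p\,d\sigma .$$
\end{proposition}

\noindent{\it Proof:} At each point choose a unit vector $e$ with $\xi=\sqrt p\,e$, and put $\rho=W(e,e)$. This quantity enters only pointwise estimates. The Cauchy--Schwarz inequality gives
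\begin{equation}\label{cs}
r=p\rho,\qquad r_2\ge p\rho^2,\qquad 7q\ge8\rho^2-2a\rho+a^2,\qquad p|b+2W\xi|^2\ge(s+2r)^2 .
\end{equation}
With $y=\rho-a/8$, the third relation says $t\ge\frac87y^2$. It follows that
$$N:=24q-3a^2-40r+5ap+15p^2=24t-40py+15p^2\ge0 .$$

\emph{Step 1: removing $\varphi$.} Put
$$R=15h+R_1+60a+420p,\qquad S=8s+2q-3ap+6r-5p^2+25a+70p .$$
Then $6S+N=R-15(h-6a)$, and so
$$7\varphi^2-30\varphi(h-6a)=(R-\varphi)^2+6(S+\varphi)^2-R^2-6S^2+2\varphi N\ge-R^2-6S^2-184N .$$
This is where the lower bound on $\varphi$ is used.

\emph{Step 2: removing the derivatives of order three and four.} Let $G'\le G$ be obtained from $G$ by replacing $510p|b+2W\xi|^2$ with $504(s+2r)^2$. Put
$$\Sigma=18s+3q+46r+2a^2-7ap-16p^2+20a+140p,\qquad V=5b+13W\xi-(4a+8p-35)\xi .$$
The integrand in the proposition is at least
$$G'-R^2-6S^2-184N-31200\,t-4\Sigma^2-252|V|^2 .$$
In this expression, the terms that contain $h$ or $b$ add up to
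$$-1800(ha+|b|^2)-12600hp-32760s_1+(2544ap+4224p^2-960a-47040p-88200)s .$$
We remove them by \eqref{id0} and \eqref{id}. The expression is then equal, modulo divergences, to
\begin{align*}
\Phi={}&84q^2+480qr-102a^2q-24apq-576p^2q-920r^2-2040pr_2\\
&-184a^2r+5952apr+6128p^2r+55a^4+82a^3p+1283a^2p^2+1414ap^3+761p^4\\
&-2520aq-26520pq-42588r_2+80888ar-784pr\\
&+1420a^3+35978a^2p+10052ap^2+5872p^3\\
&-35616q-221960r+93782a^2+17240ap-159280p^2-502740p .
\end{align*}

\emph{Step 3: removing $q$ and $r_2$.} By \eqref{id0} and \eqref{id}, each bracket in
\begin{align*}
&72352(q-a^2+7p)+61644(ap+2r)-14704(ap^2+4pr)-1388(ap^3+6p^2r)\\
&+37258(pq-a^2p-2ar+2r_2+7p^2)+1469(p^2q-a^2p^2-4apr+4pr_2+7p^3)
\end{align*}
is a divergence. We add this sum to $\Phi$ and subtract the squares
$$3(5q+14r-3a^2-ap-75a-125p)^2+(3q+10r-2a^2+ap+4p^2-45a-75p)^2 .$$
What remains is
\begin{align*}
&(869p^2+14938p+36736)\,q+(3836p+31928)\,r_2-1608r^2\\
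&+(108a^2+140ap-2280p^2+13572a-47600p-98672)\,r\\
&+24a^4+68a^3p-174a^2p^2+18ap^3+745p^4-110a^3-4190a^2p-4892ap^2+16755p^3\\
&+2530a^2+15884ap+49026p^2+3724p .
\end{align*}
By \eqref{cs}, its first two terms are at least
$$(124p^2+2134p+5248)(8\rho^2-2a\rho+a^2)+(3836p+31928)\,p\rho^2 .$$

\emph{Step 4: removing $\rho$.} After this replacement, and with $r=p\rho$, the remainder is identically equal to
\begin{align*}
&(54r+a^2-ap-20p^2+58a)^2+12(5r-p^2+2a)^2+4r^2\\
&+40p(35\rho+a-17p-9)^2+656(8\rho-a-7p)^2\\
&+\Psi_4+\Psi_3+3710(a+p)^2+932p^2+484p .
\end{align*}
By Lemma \ref{poly} this is at least $484p$. Integrating over $S^8$ finishes the proof. \hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{t2}:} Formula \eqref{FG} and Propositions \ref{dual} and \ref{sos} give \eqref{goal}. Hence $F\ge0$, which is the stated inequality. If $F=0$, then \eqref{goal} shows that the balanced representative $w$ is constant, and the volume normalization gives $w=0$. So $g$ is a conformal pull-back of $g_0$. Conversely, every such pull-back is isometric to $g_0$ and has the same determinant. \hfill$\Box$

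\end{document}
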